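\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb C}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\dG}{\check G}\newcommand{\dH}{\check H}\newcommand{\dT}{\check T}
\newcommand{\dL}{\check L}\newcommand{\dB}{\check B}
\newcommand{\dg}{\check{\mathfrak g}}\newcommand{\dhh}{\check{\mathfrak h}}
\newcommand{\du}{\check{\mathfrak u}}\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\ft}{\mathfrak t}\newcommand{\fc}{\mathfrak c}\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}\newcommand{\fw}{\mathfrak w}\newcommand{\fa}{\mathfrak a}
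\newcommand{\fm}{\mathfrak m}\newcommand{\fo}{\mathfrak o}
\newcommand{\cJ}{\mathcal J}\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\bU}{\mathbb U}\newcommand{\bV}{\mathbb V}
\newcommand{\git}{/\!\!/}\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\begin{center}
{\Large\textbf{THE BURGER-SARNAK OPERATIONS: DUAL GROUPS AND THE UNRAMIFIED PLANCHEREL FORMULA}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.5cm}
\textbf{Abstract.}\quad Clozel predicted that restriction, induction and tensor product act on the Arthur $SL_2$ of unramified representations. For an arbitrary pair $H\subset G$ of split reductive groups over the integers of any $p$-adic field, we find the direct integral decomposition of the representation which the spherical vector generates under each of these operations. Its spectrum consists exactly of the Arthur parameters with one explicit $SL_2$ and with Frobenius in one coset of a connected reductive group. The Plancherel density is an $L$-factor times the Hilbert series of a symplectic cone. We do not assume that $G/H$ is spherical, and the proof is local.

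\tableofcontents

\section{Introduction}
\subsection{Background}
Restriction to a reductive subgroup, induction from it, and tensor product preserve the automorphic dual. This is the theorem of Burger, Li and Sarnak \cite{BLS,BS}, completed by Clozel and Ullmo \cite{CU}. By comparing it with Arthur's conjectures, Clozel \cite{Cl} arrived at a purely local prediction, which we recall.

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\fo$, uniformizer $\varpi$ and residue field of order $q$. Let $G$ be a split connected reductive group over $\fo$ with complex dual group $\dG$. An \emph{$SL_2$-type} for $G$ is a homomorphism $\eta:SL_2(\C)\to\dG$. We write $\eta(z)=\eta(\diag(z,z^{-1}))$, and we denote the centralizer of $\eta$ by $Z_\eta$. If $s$ lies in a compact subgroup of $Z_\eta$, we let $\pi(s,\eta)$ be the unramified representation of $G(F)$ with Satake parameter $s\,\eta(q^{1/2})$. These are the unramified representations of \emph{Arthur type}. They are unitary by \cite{BM}.

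Clozel's conjecture says that the unramified representations weakly contained in $\pi(s,\eta)|_{H(F)}$ are of Arthur type, with a common $SL_2$-type depending only on $\eta$, and likewise for the other two operations. The resulting maps of types were computed for $GL_n$ and its Levi subgroups by Venkatesh \cite{Ve} (see also \cite{LR}). Hendrickson \cite{He} computed them for the standard embeddings among general linear, symplectic and even orthogonal groups. These computations treat one pair at a time, and the formulas in \cite{He} have several exceptional cases.

Two questions lie behind this work. First, an embedding $H\subset G$ does not in general induce a homomorphism of dual groups, so what object on the dual side produces the map of types? Second, what is the direct integral decomposition itself? The type does not tell us which representations occur, or with what measure.

The second question has been answered in situations governed by a spherical variety. The first case is Macdonald's Plancherel formula \cite{Mac}. For a large class of spherical varieties, Sakellaridis \cite{Sa} expressed the unramified Plancherel measure of $L^2(G/H)$ through an $L$-value on a dual group of $G/H$; see also \cite{SV}. The unramified computation of Ichino and Ikeda \cite{II} does the same for restriction of tempered representations from $SO_{n+1}$ to $SO_n$. Ben-Zvi, Sakellaridis and Venkatesh derive such formulas for spherical varieties from their Plancherel algebra conjecture \cite[Proposition 9.2.1]{BZSV}. Most pairs $H\subset G$ are not spherical, however, and their multiplicities are infinite. Our goal is to answer both questions, for the spherical vector, for every pair and every type.

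\subsection{The general case}
Let $H\subset G$ be a closed embedding of split connected reductive groups over $\fo$. The prime $p$ is arbitrary. We write $G_1$ for the group on which an operation starts and $G_2$ for the group on which it ends. Let $v$ be a spherical unit vector in the representation $\pi=\pi(s,\eta)$ of $G_1(F)$. We obtain a representation $\Pi$ of $G_2(F)$ with a spherical unit vector $\xi$, the \emph{basic vector}, as follows.
\begin{itemize}
\item \emph{Restriction:} $(G_1,G_2)=(G,H)$, $\Pi=\pi|_{H(F)}$ and $\xi=v$.
\item \emph{Induction:} $(G_1,G_2)=(H,G)$, $\Pi=\Ind_{H(F)}^{G(F)}\pi$, and $\xi$ is the $G(\fo)$-invariant function supported on $G(\fo)H(F)$ with $\xi(1)=v$.
\end{itemize}
A tensor product is a restriction to a diagonal subgroup. The subrepresentation generated by $\xi$ is a direct integral $\int^\oplus\pi_u\,dm(u)$ over Satake parameters $u$, where $m$ is the spectral measure of $\xi$.

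Choose split maximal tori $T_H\subset T_G$, with cocharacter lattices $\Lambda\subset\Lambda_G$. Let $\rho_H$ and $\rho_G$ be the half sums of positive roots. A type $\eta$ determines the dominant real weight $\nu_\eta$ for which $\eta(q^{1/2})$ is conjugate to $q^{\nu_\eta}$, and $\nu_\eta$ determines $\eta$ up to conjugacy. If $\nu$ is a real weight of either group and $\lambda$ is a cocharacter, we put
$$\nu[\lambda]=\max_w\,\la w\nu,\lambda\ra,$$
where $w$ runs over the Weyl group of the group to which $\nu$ belongs. By a \emph{symplectic cone} we mean an affine variety $Y$ with symplectic singularities \cite{Be} and a grading $\C[Y]=\C\oplus\bigoplus_{n>0}\C[Y]_n$ for which the symplectic form has degree $2$.

\begin{theorem}[Main results]\label{main}
Fix one of the two operations and a type $\eta$ for $G_1$. There exist
\begin{itemize}
\item a type $\eta'$ for $G_2$,
\item a reductive subgroup $D\subset Z_{\eta'}\times Z_\eta$ which maps onto $Z_\eta$ with connected kernel $S\subset Z_{\eta'}$, and
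\item a symplectic cone $Y$ on which $D$ acts, preserving the form and the grading,
\end{itemize}
which depend only on $\eta$, the two root data and the inclusion $\Lambda\subset\Lambda_G$, with the following properties. Given $s$, choose a maximal compact subgroup $D_c\subset D$ whose image contains $s$, and put $D_s=\{k:(k,s)\in D_c\}$.
\begin{enumerate}[(1)]
\item (Spectrum) The support of $m$ is exactly the set of representations $\pi(k,\eta')$ with $k\in D_s$.
\item (Plancherel measure) Let $e'$ be the nilpotent element of $\eta'$, and let $\bigoplus_{j\ge0}\fn_j$ be the decomposition of $\dg_2^{\,e'}/\Lie S$ by the weights of $\eta'(z)$. Put
$$L(k,s)=\Big(\sum_{n\ge0}\tr\big((k,s)\mid\C[Y]_n\big)\,q^{-n/2}\Big)\prod_{j\ge0}\det\big(1-q^{-1-j/2}k^{-1}\mid\fn_j\big)^{-1}.$$
If $dk$ is the invariant probability measure on the coset $D_s$, then $m$ is the image under $k\mapsto\pi(k,\eta')$ of
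$$\frac{L(k,s)\,dk}{\int_{D_s}L(k,s)\,dk}.$$
\item (Type) For any Weyl-invariant inner product, $\nu_{\eta'}$ is the shortest dominant real weight $\nu'$ of $G_2$ such that
\begin{equation}\label{ineq}
\nu'[\lambda]\ \ge\ \nu_\eta[\lambda]+\rho_H[\lambda]-\rho_G[\lambda]\qquad\text{for all }\lambda\in\Lambda.
\end{equation}
\end{enumerate}
\end{theorem}

Thus the missing homomorphism of dual groups is replaced, for each type, by the correspondence $Z_\eta\leftarrow D\rightarrow Z_{\eta'}$. The type $\eta'$ also controls the whole of $\Pi$.

\begin{corollary}\label{decay}
The matrix coefficients of a dense subspace of $\Pi$ are bounded by multiples of the spherical function of $\pi(1,\eta')$. If an unramified representation is weakly contained in $\Pi$ and its Satake parameter has absolute value $q^\nu$, then $\nu$ lies in the convex hull of the Weyl orbit of $\nu_{\eta'}$. The representation $\Pi$ is tempered if and only if $\eta'$ is trivial.
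\end{corollary}

Let us give some examples. Inducing the trivial representation, we obtain a dual group $S$ and a Plancherel formula for the basic vector of $L^2(G(F)/H(F))$, with no sphericity assumption. Here (\ref{ineq}) says that $\eta'$ is trivial exactly when $2\rho_H[\lambda]\le\rho_G[\lambda]$ on $\Lambda$, which is the temperedness criterion found for real groups by Benoist and Kobayashi \cite{BK}. If $H$ is trivial, then $S=\dG$, the cone $Y$ is the nilpotent cone, and (2) is Macdonald's formula. When $Y$ is a vector space with its usual grading, the first factor of $L(k,s)$ is an $L$-value at $\frac12$. This happens for the torus of $PGL_2$, where $Y=\C^4$. For the torus of $SL_2$ we already have $Y=\C^4/\{\pm1\}$.

Next, induce the trivial representation from $Sp_{2n}$ to $GL_{2n}$. The right side of (\ref{ineq}) is $\sum|\lambda_i|$, and the shortest solution is $(\frac12,\dots,\frac12,-\frac12,\dots,-\frac12)$. This is the partition $\la2,\dots,2\ra$, which appears in \cite{He} as an exception.

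Finally, the minimal representation of $E_8$ has $\nu_\eta=\rho-\omega_4$ in Bourbaki's numbering. For its $n$-th tensor power, (\ref{ineq}) says that $\nu'-(\rho-n\omega_4)$ is a nonnegative combination of simple roots. For $n=2,3,4$ the shortest solutions are obtained by adding $\frac12\alpha_4$, $\alpha_4$ and $\alpha_2+\alpha_3+3\alpha_4+\alpha_5$ respectively. So these powers have the types with Bala--Carter labels $E_7$, $E_6$ and $D_4$. The fifth power is tempered.

\begin{remark}
Theorem \ref{main}, like the formulas of \cite{II} and \cite{BZSV}, concerns the basic vector. Clozel's conjecture concerns all $G_2(\fo)$-fixed vectors of $\Pi$, and for the other vectors we prove only the bound in corollary \ref{decay}. Wherever the conjecture holds, its map of types is the one in part (3). Also, $D$ and $Y$ are constructed as a stabilizer and a slice in an explicit variety; we do not tabulate them.
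\end{remark}

\subsection{Setting up the proof}
Haar measures give volume one to $G(\fo)$ and $H(\fo)$. Let $\varphi_t$ be the zonal spherical function with Satake parameter $t$. For a representation $V$ of the dual group, with character $\chi_V$, let $f_V$ be the element of the spherical Hecke algebra with $\int f_V\varphi_t=\chi_V(t)$. Put $t=s\,\eta(q^{1/2})$. For both operations, the definition of $\xi$ gives
\begin{equation}\label{moment}
\int\chi_V\,dm=\la\Pi(f_V)\xi,\xi\ra=\int_{H(F)}f_V(h)\varphi_t(h)\,dh .
\end{equation}
It is therefore enough to compute these moments.

\begin{proposition}\label{key}
There exist $\eta'$, $D$ and $Y$ of the kind described in theorem \ref{main} such that $c=\int_{D_s}L(k,s)\,dk$ is nonzero and, for every representation $V$ of $\dG_2$,
$$\int_{H(F)}f_V(h)\varphi_t(h)\,dh=\frac1c\int_{D_s}\chi_V\big(k\,\eta'(q^{1/2})\big)L(k,s)\,dk.$$
\end{proposition}

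In chapter 2 we deduce the main results from this proposition and collect some known facts. In chapter 3 we attach to $H\subset G$ a Hamiltonian $\dH\times\dG$-variety $M$. Chapter 4 contains the central step, a structure theorem for singular Hamiltonian varieties whose quotient is a cone. If there is no invariant function of degree $2$, then the grading along the closed orbit comes from an $SL_2$ and the slice to that orbit is a cone. In chapter 5 we express the moments as traces on the part of $M$ lying over a Slodowy slice, and we apply the structure theorem to it. The type is unique because the closed orbit is unique.

Several ideas are borrowed. That Plancherel measures should be traces on the coordinate ring of a dual Hamiltonian variety is the idea of \cite{BZSV}. The variety $M$ is modelled on a construction of Ginzburg and Kazhdan for diagonal subgroups (see \cite{CM}) and on the ring objects of \cite{BFN2}; a similar description by regular centralizers appears for linear periods in \cite{CDMN}. The properties of $M$ in chapter 3 are auxiliary, and their proofs adapt the parity argument of \cite{Gi}, the filtration of \cite[\S6]{BFN1} and the comparison with a torus in \cite{Bel}. For smooth varieties, slice and structure theorems of the kind in chapter 4 are in \cite{Lo} and \cite[\S3]{BZSV}. In the latter the compatibility of the grading with an $SL_2$ is a hypothesis, whereas we have to prove it. We also use Kaledin's conjecture on symplectic singularities, which was proved in the recent preprint \cite{XZG} after the work of \cite{NO}.

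A function has degree $n$ for an action of $\Gm$ if $f(z\cdot x)=z^nf(x)$. The trace of a group element on a space of functions always means the trace of pullback. We identify a reductive Lie algebra with its dual by an invariant form when speaking of nilpotent elements.

\section{Preliminary results}
\subsection{Spherical functions}
For a split group with Weyl group $W$ and a dominant cocharacter $\mu$, Macdonald's formula \cite{Mac} is
\begin{equation}\label{macd}
\varphi_t(\varpi^\mu)=\frac{k_\mu(t,q^{-1/2})}{k_0(q^{-1/2})},\qquad
k_\mu(t,z)=z^{2\rho[\mu]}\sum_{w\in W}w\Big(t^\mu\prod_{\alpha>0}\frac{1-z^2t^{-\check\alpha}}{1-t^{-\check\alpha}}\Big).
\end{equation}
Here $k_\mu$ is a Laurent polynomial and $k_0=\sum_wz^{2\ell(w)}$. We put $k_{w\mu}=k_\mu$. The Kato--Lusztig formula \cite{Kat} is
\begin{equation}\label{kato}
f_V(\varpi^\mu)=q^{-\rho[\mu]}m_V^\mu(q^{-1}),
\end{equation}
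where $m_V^\mu$ is Lusztig's $q$-analogue of weight multiplicity. In particular $f_V\ge0$. We also use the standard estimates $|\varphi_t|\le\varphi_{|t|}$ and, for real $\nu$,
\begin{equation}\label{est}
q^{\nu[\mu]-\rho[\mu]}\ll\varphi_{q^\nu}(\varpi^\mu)\ll(1+|\mu|)^Nq^{\nu[\mu]-\rho[\mu]},\qquad
\varphi_{q^\nu}(g_1gg_2)\ll_{g_1,g_2}\varphi_{q^\nu}(g).
\end{equation}
The double coset of $\varpi^\mu$ has volume comparable to $q^{2\rho[\mu]}$.

\begin{lemma}\label{hull}
Let $\Phi$ be the diagonal matrix coefficient of a spherical vector in a unitary representation. Suppose that $|\Phi(\varpi^\mu)|\ll(1+|\mu|)^Nq^{\nu[\mu]-\rho[\mu]}$ with $\nu$ dominant, and put $\bar\nu=\frac12(\nu-w_0\nu)$. Then $\log_q|u|$ lies in the convex hull of $W\bar\nu$ for every $u$ in the support of the spectral measure.
\end{lemma}
\begin{proof}
Let $V$ be irreducible of highest weight $\mu$. The integral of $|\chi_V|^{2n}$ against the spectral measure is $\int(f_V*f_{V^*})^{*n}\Phi$. By positivity and (\ref{est}), it is at most a polynomial in $n$ times $(\chi_V(q^\nu)\chi_{V^*}(q^\nu))^n$. Hence $|\chi_V(u)|\le(\dim V)q^{\bar\nu[\mu]}$ on the support. By Weyl's formula, $\sum_wu^{nw\mu}$ is a signed sum of at most $|W|$ irreducible characters with highest weights in the convex hull of $Wn\mu$. So these power sums are at most a polynomial in $n$ times $q^{n\bar\nu[\mu]}$. It follows that $|u^{w\mu}|\le q^{\bar\nu[\mu]}$ for all $w$ and $\mu$.
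\end{proof}

\begin{proof}[Proof of theorem \ref{main} assuming proposition \ref{key}]
Let $m'$ be the complex measure described in part (2). It has the same moments as $m$. We have $\overline{\chi_V}=\chi_{V^*}$ on the support of $m$ by unitarity. The same holds on the support of $m'$, because the Weyl element of $\eta'(SL_2)$ commutes with $k$. Both supports are compact, so $m=m'$ by the Stone--Weierstrass theorem. This proves (2).

The set $D_s$ is a coset of a connected compact group, and $L(k,s)$ is real analytic and invariant under conjugation by that group. By Weyl's integration formula for such a coset, $m$ is the image of a real analytic density on a translate $C$ of a compact subtorus of $\dT_2$, and $C$ has the same image in $\dT_2/W_2$ as $D_s\,\eta'(q^{1/2})$. Average the density over the stabilizer of $C$ in $W_2$. The general fibres of $C\to\dT_2/W_2$ are orbits of this stabilizer. The averaged density is analytic and not identically zero, so it vanishes on no open subset of $C$. This proves (1).

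For (3), take $s=1$ and put $\Phi(g)=\la\Pi(g)\xi,\xi\ra$. For restriction, $\Phi$ is the restriction of $\varphi_t$. For induction, $\Phi(g)$ is the integral of $\varphi_t$ over $H(F)\cap G(\fo)gG(\fo)$, divided by the volume of $G(\fo)gG(\fo)$. In both cases (\ref{est}) shows that, up to factors polynomial in $\mu$,
$$\Phi(\varpi^\mu)\quad\text{is comparable to}\quad q^{-\rho_2[\mu]}\sum_{\lambda\in\Lambda\cap W_2\mu}q^{\nu_\eta[\lambda]+\rho_H[\lambda]-\rho_G[\lambda]}.$$
By (1) we have $\Phi\le\varphi_{\eta'(q^{1/2})}$. Applying this to large multiples of $\lambda$ shows that $\nu_{\eta'}$ satisfies (\ref{ineq}). If $\nu'$ is any dominant solution, lemma \ref{hull} puts $\nu_{\eta'}$ in the convex hull of $W_2\bar\nu'$, so $|\nu_{\eta'}|\le|\nu'|$. The dominant solutions form a closed convex set, which has only one shortest element.
\end{proof}

\begin{proof}[Proof of corollary \ref{decay}]
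For restriction, take the span of the vectors $\pi(g)v$. For induction, take the functions $x\mapsto\int_{H(F)}f(xh)\pi(h)v\,dh$ with $f\in C_c(G(F))$, and bound $|f|$ by a combination of characteristic functions of cosets $gG(\fo)$. Since $|\varphi_t|\le\varphi_{|t|}$, in both cases a matrix coefficient is bounded by a finite combination of two-sided translates of the function $\Phi$ above. The first assertion now follows from (\ref{est}), and the second from lemma \ref{hull}. If $\eta'$ is trivial, these coefficients are in $L^{2+\epsilon}$ modulo the center and $\Pi$ is tempered by \cite{CHH}. The converse follows from theorem \ref{main}(1).
\end{proof}

The rest of the paper proves proposition \ref{key}. We choose an embedding of $F$ in $\C$ and regard $H\subset G$ as complex groups.

\subsection{Regular centralizers}
In this section and the next we work with one group $G$. Put $\ft=\Lie T=(\Lie\dT)^*$ and $\fc=\ft/W=\dg^*\git\dG$. Fix a pinning of $\dG$ with Borel subgroup $\dB$, and let $\du$ be the nilradical of $\Lie\dB$. Let $\kappa:\fc\to\dg^*$ be the Kostant section and $J\to\fc$ the smooth commutative group scheme of its stabilizers. For $x\in\ft$ we write $\kappa(x)$ and $J_x$ for the values at the image of $x$, and $L_x$ for the centralizer of $x$ in $G$.

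By Kostant's theorem there is a morphism $u:\ft\to\dG$ such that $y(x)=\Ad(u(x))^{-1}\kappa(x)$ lies in $\du^\perp$ and restricts to $x$ on $\Lie\dT$. If $j\in J_x$, then $u(x)^{-1}ju(x)\in\dB$, and we call its image in $\dT$ by the name $\iota_x(j)$. We use the following facts; see \cite{DG} and \cite[\S2.4]{Ngo}.
\begin{itemize}
\item We have $\iota_{wx}=w\,\iota_x$. The image of $\iota_x$ is the center of $\dL_x$, and $\iota_x$ is an isomorphism for regular $x$.
\item For a $\fc$-scheme $X$, the map $\iota$ identifies $J(X)$ with the $W$-equivariant maps $X\times_\fc\ft\to\dT$ on which each $\check\alpha$ takes the value $1$ at all geometric points where $\alpha$ vanishes.
\end{itemize}

The map $\dG\times\fc\to\dg^*_\reg$, $(g,a)\mapsto\Ad(g)\kappa(a)$, is a $J$-torsor. The form $\theta_G=\la\kappa(a),g^{-1}dg\ra$ on $\dG\times\fc$ has symplectic differential. If $g=g_1b\,u(x)^{-1}$, where $g_1\in\dG$, $b\in\dB$ and $x\in\ft$ depend on parameters, then
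\begin{equation}\label{theta}
\theta_G=\la\Ad(b)y(x),g_1^{-1}dg_1\ra+\la x,d\log\bar b\ra-\la y(x),u^{-1}du\ra,
\end{equation}
where $\bar b$ is the image of $b$ in $\dT$. In particular, replacing $g$ by $gj$ adds $\la x,d\log\iota_x(j)\ra$ to $\theta_G$. We let $\Gm$ act by $z\cdot(g,x)=(g\,z^{2\rho},z^2x)$. This commutes with $W$, and it gives degree $2$ to $\theta_G$ and to $\Ad(g)\kappa(a)$.

\subsection{Line bundles and the affine Grassmannian}
For a character $\mu$ of $\dT$, put
$$N_\mu=\{f\in\C[\dG\times\ft]:f(gj,x)=\mu(\iota_x(j))f(g,x)\text{ for }j\in J_x\}=\bigoplus_VV^*\otimes V^\mu .$$
Here $V$ runs over the irreducible representations of $\dG$, and $V^\mu\subset V\otimes\C[\ft]$ is the submodule on which $J$ acts through $\mu\circ\iota$. The action of $w$ on $\ft$ identifies $N_\mu$ with $N_{w\mu}$.

Let $\tg=\dG\times^{\dB}\du^\perp$. Its regular part is $\dg^*_\reg\times_\fc\ft$ and has complement of codimension at least $2$. Hence $N_\mu$ is the space of sections of the line bundle $\cO(\mu)$ on $\tg$. Explicitly, $f$ corresponds to the regular function $\tilde f$ on $\dG\times\du^\perp$ with
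\begin{equation}\label{section}
f(g_1b\,u(x)^{-1},x)=\mu(\bar b)\,\tilde f(g_1,\Ad(b)y(x)).
\end{equation}

\begin{lemma}\label{N}
\begin{enumerate}[(1)]
\item $V^\mu$ is a graded free $\C[\ft]$-module. Its graded rank at $z=q^{-1/2}$ is $f_V(\varpi^\mu)$.
\item $N_\mu$ has a finite $\dG\times\Gm$-equivariant free resolution over $\C[\dg^*]$, and the alternating sum of the traces of $(t,z)$ on its generators is $k_\mu(t,z)$.
\item The algebra $\bigoplus_\mu N_\mu$ is finitely generated.
\item If $\mu$ extends to a character of $\dL_x$, then $\cO(\mu)$ has no base point over $x$.
\item Let $\fa\subset\ft$ be a subspace containing $\mu$. Then $N_\mu\otimes_{\C[\ft]}\C[\fa]$ is the space of all regular functions on $\dG\times\fa$ satisfying the equation which defines $N_\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), (2) and (5) we may take $\mu$ dominant. By \cite{Br}, $\cO(\mu)$ has no higher cohomology on the fibre $T^*(\dG/\dB)$ of $\tg\to\ft$ over $0$, and the graded multiplicity of $V^*$ in its sections there is $m_V^\mu$. It follows that $\cO(\mu)$ has no higher cohomology on $\tg$, that $N_\mu$ is free over $\C[\ft]$, and that its formation commutes with base change. The sections $\la v^*,g\,u(x)v_\mu\ra$ given by a vector $v_\mu$ of highest weight $\mu$ have degree $2\rho[\mu]$. So (1) follows from (\ref{kato}). Part (2) follows from the Koszul resolution of $\tg$ in $\dG/\dB\times\dg^*$ and Weyl's character formula.

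For dominant $\mu$ the bundle $\cO(\mu)$ is globally generated, and $\tg$ is projective over $\dg^*$. So the sum of the $N_\mu$ over the dominant cone is finitely generated. The same holds for each Weyl chamber, which gives (3).

Let $L\supset T$ be a Levi subgroup and $\ft^L=\{x:L_x\subset L\}$, a principal open subset of $\ft$. Over $\ft^L$, the variety $\tg$ is induced from the corresponding variety for $\dL$. If $\mu$ is a character of $\dL$, then over $\ft^L$ the bundle $\cO(\mu)$ is pulled back from the affine variety $\dG/\dL$. This proves (4).

For (5) we must extend a section from the regular part of the smooth variety $\tg\times_\ft\fa$. The regular part is dense in every fibre over $\fa$, so we need only do this over a dense open set $\fa'\subset\fa$. Take $\fa'$ on which $L_x=L$ is constant; then $\mu$ is a character of $\dL$. The regular part over $\fa'$ is open in the normal variety $\dG\times^{\dL}(\fa'\times\mathcal N_{\dL})$, where $\mathcal N_{\dL}$ is the nilpotent cone, and its complement has codimension at least $2$. The section extends to that variety, and we pull it back.
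\end{proof}

Let $\IC_V$ be the perverse sheaf on the affine Grassmannian $\Gr_G$ which corresponds to an irreducible $V$. The $T$-fixed points of $\Gr_G$ are the cocharacters $\mu$. We need the following form of the equivariant Satake correspondence \cite{Gi,BF,YZ,GR}.

\begin{theorem}\label{satake}
There is an isomorphism of $\C[\ft]$-modules $H^*_T(\Gr_G,\IC_V)\cong V\otimes\C[\ft]$ which, over the regular part of $\ft$, carries the decomposition by fixed points to the decomposition by characters of $J\cong\dT$. The equivariant stalks and costalks at the fixed points are free, and their degrees all have the same parity. Restriction to the stalk at $\mu$ is surjective, and the costalk at $\mu$ maps isomorphically onto $V^\mu$.
\end{theorem}

\section{The dual variety of an embedding}
From now on $\ft=\ft_H$ and $\fc=\fc_H$, and objects attached to $G$ carry a subscript or superscript.

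\subsection{Construction}
Let $\cJ$ be the pullback of $J_G$ along $\fc\to\fc_G$. The inclusion $\Lambda\subset\Lambda_G$ gives a surjection $\dT_G\to\dT_H$.

\begin{lemma}
There is a unique homomorphism $\phi:\cJ\to J_H$ over $\fc$ such that, for $x\in\ft$, the element $\iota_x(\phi(j))$ is the image of $\iota_x(j)$ in $\dT_H$.
\end{lemma}
\begin{proof}
We check the two conditions in section 2.2 for the map $\cJ\times_\fc\ft\to\dT_H$. An element normalizing $T_H$ also normalizes $Z_G(T_H)$, and can be multiplied by an element of that group so as to normalize $T_G$. So each element of $W_H$ is the restriction of one of $W_G$, and the map is equivariant. If a root $\alpha$ of $H$ vanishes at $x$, its root $SL_2$ maps to $L_x\subset G$. Then $\check\alpha$ is in the coroot lattice of $L_x$, and so it is trivial on the center of $\dL_x$.
\end{proof}

Let $\cJ$ act on $\dH\times\dG\times\fc$ by $(h,g,a)j=(h\phi(j),gj,a)$, and define
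$$M^\circ=(\dH\times\dG\times\fc)/\cJ,\qquad R=\C[M^\circ],\qquad M=\Spec R.$$
The quotient $M^\circ$ is an $\dH$-torsor over $\dg^*_\reg\times_{\fc_G}\fc$. It is therefore smooth, irreducible and quasi-affine. The group $\dH\times\dG$ acts by left translation, and $\Gm$ acts on both factors as in section 2.2. We have maps
$$p_H=\Ad(h)\kappa_H(a)\in\dhh^*,\qquad p_G=\Ad(g)\kappa_G(a)\in\dg^*.$$

By the sentence following (\ref{theta}), the form $\theta=\theta_G-\theta_H$ descends to $M^\circ$. The form $\omega=d\theta$ is symplectic. Indeed $\dH\times\dG\times\fc$ has codimension $\dim\fc_G$ in the symplectic manifold $(\dH\times\fc)\times(\dG\times\fc_G)$, so the kernel of the restricted form is no larger than the tangent space to a $\cJ$-orbit. The moment map is $(-p_H,p_G)$. Both it and $\omega$ have degree $2$.

Put $L=Z_G(T_H)$. The inclusion of $T_H$ in the center of $L$ gives a surjection $\dL\to\dT_H$. Its kernel is connected, because $\Lambda$ is saturated in $\Lambda_G$. For general $a\in\fc$, the group $\cJ_a$ is the centralizer of a principal nilpotent element in $\dL$, and $\phi$ is the restriction of $\dL\to\dT_H$. In particular $\phi$ is generically surjective. Thus
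\begin{equation}\label{invariants}
R^{\dG}=\C[\dhh^*],\qquad R^{\dH}=\C[\dg^*\times_{\fc_G}\fc].
\end{equation}
For the second equality we use that $\dg^*\times_{\fc_G}\fc$ is a complete intersection in which the irregular elements have codimension at least $2$. Moreover, \'etale locally near a general $a$, the family $M^\circ\to\fc$ is constant with fibre $(\dH\times\dG\times\mathcal N^\reg_{\dL})/\dL$. Since $\mathcal N_{\dL}$ is normal, the general fibre of $M$ is
\begin{equation}\label{fibre}
M_a\cong(\dH\times\dG\times\mathcal N_{\dL})/\dL .
\end{equation}

\subsection{The Schubert filtration}
Put $\tilde R=R\otimes_{\C[\fc]}\C[\ft]=\C[\dH\times\dG\times\ft]^{\cJ}$. For $\mu\in\Lambda$, put
$$\bar N_\mu=N^G_\mu\otimes_{\C[\ft_G]}\C[\ft],\qquad P_\mu=N^H_{-\mu}\otimes_{\C[\ft]}\bar N_\mu\subset\tilde R .$$
Let $\Delta$ be the product of the roots of $H$. Where $\Delta\ne0$, the group $J_H\cong\dT_H$ acts by right translation on the factor $\dH$. By lemma \ref{N}(5) its weight decomposition is
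$$\tilde R[\Delta^{-1}]=\bigoplus_{\mu\in\Lambda}P_\mu[\Delta^{-1}].$$
We write $f=\sum f_\mu$ accordingly, and we call $\{\mu:f_\mu\neq0\}$ the support of $f$.

Let $C_\mu\subset\Gr_H$ be the Iwahori orbit of $\mu$. It is an affine space, of dimension $d_\mu$ say. Let $\epsilon_\mu\in\C[\ft]$ be the product of the weights of $T_H$ on it. We choose the Iwahori subgroup so that, for dominant $\lambda$, the cell $C_\lambda$ is open in the spherical orbit of $\lambda$. Then
\begin{equation}\label{cells}
\epsilon_\lambda=\prod_{\alpha>0}\alpha^{\la\alpha,\lambda\ra},\qquad\sum_{\mu\in W_H\lambda}q^{d_\mu}=\mathrm{vol}\big(H(\fo)\varpi^\lambda H(\fo)\big).
\end{equation}

\begin{lemma}\label{leading}
Let $\Omega\subset\Lambda$ be a finite set such that $\Gr_\Omega=\bigcup_{\mu\in\Omega}C_\mu$ is closed, and suppose that $C_\mu$ is open in $\Gr_\Omega$. As $f$ runs over the elements of $\tilde R$ with support in $\Omega$, the component $f_\mu$ runs over exactly $\epsilon_\mu^{-1}P_\mu$.
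\end{lemma}
\begin{proof}
Write $T=T_H$. For irreducible representations $U$ of $\dH$ and $V$ of $\dG$, theorem \ref{satake} gives
$$\bU=U\otimes\C[\ft]=H_T^*(\Gr_H,\IC_U),\qquad\bV=V\otimes\C[\ft]=H_T^*(\Gr_G,\IC_V).$$
Let $\bU_\mu$ be the stalk of $\IC_U$ at $\mu$ and $\bV^\mu$ the costalk of $\IC_V$ at $\mu$, both $T$-equivariant. By theorem \ref{satake} and lemma \ref{N}(5), $\bV^\mu$ is the submodule of $\bV$ on which $\cJ$ acts through $\mu$. The functions $\la v^*,gA(x)h^{-1}u\ra$ identify the multiplicity space of $U\otimes V^*$ in $\tilde R$ with $\Hom_\cJ(\bU,\bV)$, and its multiplicity space in $P_\mu$ with $\Hom_{\C[\ft]}(\bU_\mu,\bV^\mu)$.

\textbf{The upper bound:} The restriction of $\IC_U$ to each cell is a sum of shifted constant sheaves, all of one parity. Hence $\bU$ maps onto $H_T^*(\Gr_\Omega,\IC_U)$. This module receives the compactly supported cohomology of $C_\mu$, whose image in $\bU_\mu$ is $\epsilon_\mu\bU_\mu$. So for $w\in\bU_\mu$ there is $\tilde w\in\bU$ with component $\epsilon_\mu w$ at $\mu$ and component $0$ at the other points of $\Omega$. If $A\in\Hom_\cJ(\bU,\bV)$ has support in $\Omega$, then $\epsilon_\mu A_\mu(w)=A(\tilde w)$. This element lies in $\bV$ and transforms by $\mu$. Therefore $A_\mu(w)\in\epsilon_\mu^{-1}\bV^\mu$.

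\textbf{The lower bound:} Let $\mathcal F$ be the $!$-restriction of $\IC_V$ to $\Gr_\Omega\subset\Gr_G$. It is equivariant for the Iwahori subgroup of $H$. Its $!$-restriction to a cell $C_\lambda$ is therefore pulled back from a point, and has costalk $\bV^\lambda$. On an affine space, the map from the costalk of such a complex to its stalk is multiplication by the Euler class. So the stalk is identified with $\epsilon_\lambda^{-1}\bV^\lambda$. Now filter
$$E=\Ext_T^*(\IC_U|_{\Gr_\Omega},\mathcal F)$$
by cells. The cell $C_\lambda$ contributes $\Hom_{\C[\ft]}(\bU_\lambda,\epsilon_\lambda^{-1}\bV^\lambda)$. All contributions have the same parity, so the connecting maps vanish and $E$ maps onto the contribution of the open cell $C_\mu$.

An element of $E$ induces a map $A:\bU\to H_T^*(\mathcal F)\to\bV$. By localization, $A$ is a sum of maps from $\bU_\lambda$ to $\bV^\lambda[\Delta^{-1}]$ with $\lambda\in\Omega$, and its component at $\mu$ is its restriction to $C_\mu$. In particular $A$ commutes with $\cJ$ where $\Delta\neq0$, and hence everywhere, since $\cJ$ is flat. So every element of $\Hom(\bU_\mu,\epsilon_\mu^{-1}\bV^\mu)$ occurs as $A_\mu$.
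\end{proof}

\begin{corollary}
The algebra $R$ is finitely generated.
\end{corollary}
\begin{proof}
Let $\tilde R_n$ consist of the elements supported where $2\rho_H[\mu]\le n$, and put $R_n=R\cap\tilde R_n$. These are multiplicative filtrations. We have $\tilde R_n=R_n\otimes_{\C[\fc]}\C[\ft]$, because both sides are saturated submodules of $\tilde R$ and they agree generically by Galois descent.

Send $f\in R_n$ to the sum of its components $f_\lambda$ with $\lambda$ dominant and $2\rho_H[\lambda]=n$. Since the support of $f$ is $W_H$-stable, this is injective on $R_n/R_{n-1}$. Since $\la\rho_H,\mu\ra=\rho_H[\mu]$ only for dominant $\mu$, it is multiplicative. By lemma \ref{leading} it embeds $\gr R$ in
$$Q=\bigoplus_{\lambda\text{ dominant}}\epsilon_\lambda^{-1}P_\lambda,$$
and $Q=\C[\ft]\cdot\gr R$. As $\gr R$ contains $\C[\fc]$, the ring $Q$ is a finite $\gr R$-module.

By (\ref{cells}), $Q$ is isomorphic to the sum of the $P_\lambda$ over the dominant cone. This is finitely generated by lemma \ref{N}(3), since $\bigoplus_\mu P_\mu$ is a ring of torus invariants in $(\bigoplus N^H_\mu)\otimes_{\C[\ft_G]}(\bigoplus N^G_\mu)$. By the Artin--Tate lemma $\gr R$ is finitely generated, and hence so is $R$.
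\end{proof}

\subsection{The singularities}
\begin{lemma}\label{sing}
The variety $M$ has symplectic singularities.
\end{lemma}
\begin{proof}
The variety $M$ is normal. Since $\C[M^\circ]=\C[M]$, the complement of $M^\circ$ has codimension at least $2$, so $\omega$ is symplectic on the whole smooth locus. It suffices to show that $\theta$ has no pole along any prime divisor $E$ of a resolution $X\to M$.

A pole survives pullback to a finite cover. After replacing $X$ by a normal finite cover, we may assume that $X\to M$ lifts to a rational map $(h,g,x)$ into $\dH\times\dG\times\ft$. The map $x$ is regular, since $\ft\to\fc$ is finite. We work near a general point $o\in E$, where $E$ has a local equation $r$. Flag varieties are proper, so we can write
$$g=g_1b_G\,u_G(x)^{-1},\qquad h=h_1b_H\,u_H(x)^{-1},$$
with $g_1,h_1$ regular at $o$ and $b_G,b_H$ rational maps to the Borel subgroups. The element $\Ad(b_G)y_G(x)=\Ad(g_1)^{-1}p_G$ is regular at $o$, and similarly for $H$. Let $\tau$ be the image of $\bar b_G$ in $\dT_H$ divided by $\bar b_H$, and let $\beta\in\Hom(\Lambda,\mathbb Z)$ be its order along $E$. By (\ref{theta}),
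$$\theta=\la x,\beta\ra\frac{dr}r+(\text{a form regular at }o).$$
So we must show that $\la x(o),\beta\ra=0$.

Let $\Lambda_0\subset\Lambda$ be the common kernel of the roots of $G$ and of $H$ which vanish at $x(o)$. Then $x(o)\in\Lambda_0\otimes\C$. If $\mu\in\Lambda_0$, then lemma \ref{N}(4) and (\ref{section}) provide an element of $P_\mu$ whose pullback to $X$ is $\mu(\tau)$ times a unit at $o$. Elements of $P_\mu\subset\tilde R$ are regular on $X$, so $\la\mu,\beta\ra\ge0$. The same applies to $-\mu$. Hence $\beta$ vanishes on $\Lambda_0$, and so at $x(o)$.
\end{proof}

\section{Hamiltonian varieties with conical quotient}
\subsection{Kaledin's conjecture}
We use the following theorem, conjectured by Kaledin \cite{Kal}.

\begin{theorem}[{\cite[\S6]{XZG}}]\label{kaledin}
Let $(\hat\cO,\fm)$ be the completed local ring at a point of a variety with symplectic singularities. There is an action of $\Gm$ on $\hat\cO$ with positive weights on $\fm/\fm^2$ for which the symplectic form is homogeneous of positive degree.
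\end{theorem}

\begin{corollary}\label{equivariant}
If a reductive group acts algebraically on $\hat\cO$ and multiplies the symplectic form by a character, then the action of $\Gm$ can be chosen to commute with it.
\end{corollary}
\begin{proof}
The automorphisms of $\hat\cO$ which rescale the Poisson bracket, taken together with the scaling factor, form a pro-affine algebraic group. The kernel of its map to $GL(\fm/\fm^2)\times\Gm$ is pro-unipotent. By the Levi decomposition \cite{HM}, it has a reductive algebraic subgroup $\mathbf L$ into which every reductive subgroup can be conjugated. We may assume that $\mathbf L$ contains the image of the given group, and that the action of theorem \ref{kaledin} is a cocharacter of a maximal torus $\mathbf T\subset\mathbf L$. The sum of its conjugates under $N_{\mathbf L}(\mathbf T)/\mathbf T$ is central in $\mathbf L$ and still has positive weights on $\fm/\fm^2$ and on the form.
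\end{proof}

\subsection{The structure theorem}
Let $\Gamma$ be a reductive group and $X$ an affine variety with symplectic singularities, neither assumed connected. Suppose that $\Gamma$ acts on $X$, preserving the form $\omega$, with an equivariant moment map $p$. Suppose that $\Gm$ acts, commuting with $\Gamma$, so that $\omega$ and $p$ have degree $2$. We assume that
\begin{equation}\label{hyp}
\C[X]^\Gamma=\C\oplus\bigoplus_{n>0}\C[X]^\Gamma_n\qquad\text{and}\qquad\C[X]^\Gamma_2=0.
\end{equation}
Let $o$ be a point of the closed $\Gamma$-orbit over the vertex of $X\git\Gamma$. Its stabilizer $\Gamma_o$ is reductive.

\begin{proposition}\label{structure}
There is a homomorphism $\eta':SL_2\to\Gamma$ which centralizes $\Gamma_o$, has nilpotent element $e'=p(o)$, and has the following properties.
\begin{enumerate}[(1)]
\item The action $z*x=\eta'(z)^{-1}z\cdot x$ fixes $o$.
\item $X=\Gamma\times^{\Gamma_o}\Sigma$, where $\Sigma\subset X$ is an irreducible closed subvariety which is stable under $\Gamma_o$ and is contracted to $o$ by the action $*$.
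\item There is a symplectic cone $Y$ with an action of $\Gamma_o$ such that, as graded representations of $\Gamma_o$,
$$\C[\Sigma]\cong\C[Y]\otimes\Sym\fn,\qquad\fn=(\Lie\Gamma)^{e'}/\Lie\Gamma_o .$$
Here the part of $\fn$ of weight $j$ for $\eta'(z)$ has degree $j+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The orbit $\Gamma o$ is stable under $\Gm$. So the stabilizer $\Gamma^+$ of $o$ in $\Gamma\times\Gm$ is a reductive extension of $\Gm$ by $\Gamma_o$. The only $\Gamma\times\Gm$-invariant functions are constant. By Luna's theorem \cite{Lu}, $X=\Gamma\times^{\Gamma_o}\Sigma$ for a closed $\Gamma^+$-stable subvariety $\Sigma$ whose only closed $\Gamma^+$-orbit is $\{o\}$. It is normal and connected, hence irreducible.

Call a function \emph{quadratic} if $\Gamma^+$ acts on it through the character $(g,z)\mapsto z^2$. Since $\C[\Sigma]^{\Gamma_o}=\C[X]^\Gamma$, there is no nonzero quadratic function on $\Sigma$. By complete reducibility there is none in the completed local ring at $o$, or in any equivariant quotient of it.

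\textbf{A Poisson transversal:} Choose a $\Gamma^+$-stable decomposition $\Lie\Gamma=\Lie\Gamma_o\oplus\fn\oplus\fr$ in which the first two summands make up $(\Lie\Gamma)^{e'}$. Let $\fw_\fn$ and $\fw_\fr$ be the spaces of functions $\la p-e',\zeta\ra$ with $\zeta$ in $\fn$ and in $\fr$. Choose also a $\Gamma^+$-stable space $\fw^*$ of functions vanishing at $o$, whose derivatives at $o$ vanish along $\fr$ and pair perfectly with $\fn$.

Consider Poisson brackets at $o$. On $\fw_\fr$ the bracket is the Kirillov form of $e'$, which is nondegenerate. This space is orthogonal to $\fw_\fn$ and $\fw^*$. The space $\fw_\fn$ is isotropic and pairs perfectly with $\fw^*$. So the bracket is nondegenerate on $\fw=\fw_\fr\oplus\fw^*\oplus\fw_\fn$.

Let $Y_0$ be the zero scheme of $\fw$. The Hamiltonian flows of $\fw$ identify the germ of $X$ at $o$ with the product of the germ of $Y_0$ and a smooth germ having coordinates $\fw$ (cf.\ \cite[\S3]{Kal}). Near $o$, therefore, $Y_0$ has rational Gorenstein singularities and $\omega$ is nondegenerate on its smooth locus. By \cite{Na} it has symplectic singularities there.

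Let $\hat\Sigma'$ be the completion at $o$ of the zero scheme of $\fw_\fr\oplus\fw^*$. The map $(\zeta,x)\mapsto\exp(\zeta)x$ identifies the completions of $(\fn\oplus\fr)\times\Sigma$ and $X$. The derivatives of $\fw_\fr\oplus\fw^*$ pair perfectly with $\fn\oplus\fr$, so $\hat\Sigma'$ is a graph over the completion $\hat\Sigma$. Thus $\hat\Sigma'\cong\hat\Sigma$, equivariantly for $\Gamma^+$. A basis of $\fw_\fn$ is a regular sequence on $\hat\Sigma'$ with independent differentials, and it cuts out the completion $\hat Y_0$. Neither $\hat\Sigma'$ nor $\hat Y_0$ carries a nonzero quadratic function.

\textbf{The $SL_2$:} The Lie algebra of the center of $\Gamma^+$ contains a semisimple element $(-\gamma,1)$. Both $\gamma$ and $e'$ lie in the reductive Lie algebra $(\Lie\Gamma)^{\Gamma_o}$, and $[\gamma,e']=2e'$ because $p$ has degree $2$. By the graded Jacobson--Morozov theorem there is an $\mathfrak{sl}_2$-triple $(e',h',f')$ in that algebra which commutes with $\gamma-h'$. Let $\eta'$ be the corresponding homomorphism.

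The element $\gamma-h'$ centralizes $e'$ and is fixed by $\Gamma^+$. Its component $\zeta$ in $\fn$ is then fixed too, so $\la p-e',\zeta\ra$ is a quadratic function in $\fw_\fn$. It must vanish on $\hat\Sigma'$, and so $\zeta=0$. Therefore $\gamma-h'\in\Lie\Gamma_o$, and $\delta=(-h',1)$ is an element of $\Lie\Gamma^+$ fixed by $\Gamma^+$. This proves (1).

\textbf{Contraction:} By corollary \ref{equivariant}, $\hat Y_0$ has an action of $\Gm$ with positive weights which commutes with $\Gamma^+$. Let $E$ be its Euler vector field and $\ell>0$ the degree of $\omega$. The vector field $\upsilon=\delta-\frac2\ell E$ preserves $\omega$ and commutes with $E$, so it preserves $i_E\omega$. On the regular locus Cartan's formula gives
$$0=d(i_\upsilon i_E\omega)+\ell\,i_\upsilon\omega .$$
The function $i_\upsilon i_E\omega$ extends to $\hat Y_0$ by normality. It is quadratic, because $\upsilon$ and $E$ are $\Gamma^+$-invariant. So it is zero. Hence $i_\upsilon\omega=0$, that is, $\delta=\frac2\ell E$.

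The action $*$ therefore has positive weights on the cotangent space of $Y_0$ at $o$. Its finite vectors in the completed local ring form the coordinate ring of a symplectic cone $Y$ with completion $\hat Y_0$. If $\zeta\in\fn$ has weight $j$, then $j\ge0$ since $\zeta$ centralizes $e'$, and the corresponding function in $\fw_\fn$ has degree $j+2$. So all weights on the cotangent space of $\Sigma$ at $o$ are positive. As $\Sigma$ is irreducible, $\C[\Sigma]$ is positively graded, which proves (2). Part (3) follows from the regular sequence $\fw_\fn$.
\end{proof}

\section{Restriction and induction}
We now treat the two operations together. Let $p_1:M\to\dg_1^*$ be $p_G$ for restriction and $p_H$ for induction.

\subsection{The slice attached to a type}
Let $(e,h,f)$ be the triple of $\eta$, let $\cS=e+\dg_1^{\,f}$ be the Slodowy slice, and put $M_\eta=p_1^{-1}(\cS)$. The group $\dG_2\times Z_\eta$ acts on $M_\eta$. We let $z\in\Gm$ act on it by the old action of $z$ followed by $\eta(z)^{-1}$. By (\ref{invariants}),
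$$B:=M_\eta\git\dG_2=\cS\times_{\fc_{G_1}}\fc .$$
The ring $\C[B]$ is generated in degrees at least $2$. Its part of degree $2$ is spanned by the components of the moment map along $\Lie Z_\eta$ and along the center of $\dhh$.

The map $\dG_1\times\cS\to\dg_1^*$ is smooth, and hence so is $\dG_1\times M_\eta\to M$. It follows that $M_\eta$ is normal and that an equivariant resolution of $M$ restricts to a resolution of $M_\eta$. Since $\cS$ is a Poisson transversal, $\omega$ is nondegenerate on the smooth locus of $M_\eta$. By lemma \ref{sing}, $M_\eta$ has symplectic singularities.

The group $\dG_2\times Z_\eta$ may have invariants of degree $2$, coming from its center. We remove them with an involution.

\begin{lemma}\label{chevalley}
The action of $\dG_2\times Z_\eta$ on $M_\eta$ extends to an action of a group $\Gamma$, containing it with index $2$, which satisfies the hypotheses of section 4.2.
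\end{lemma}
\begin{proof}
Let $\sigma$ be the pinned involution of $\dG$, and of $\dH$, which acts on the torus by $-w_0$. It acts on $\fc_G$ and $\fc$ through $x\mapsto-x$, it commutes with the Kostant sections, and $\iota_{-x}(\sigma j)=\iota_x(j)^{-1}$. So it commutes with $\phi$ and acts on $M$. This action preserves $\theta$ and commutes with $\Gm$, and the moment map is equivariant for it. Let $\Gamma$ be the centralizer of $\eta(SL_2)$ in $(\dG_2\times\dG_1)\rtimes\la\sigma\ra$.

Let $A$ be a maximal torus of $Z_\eta$ and $\dL$ its centralizer in $\dG_1$. We may assume that $\dT_1$ contains $A$ and the elements $\eta(z)$. Some element of $\dG_1\sigma$ inverts $\dT_1$. It preserves $\dL$ and sends $h$ to $-h$, so it sends $\eta$ to an $\dL$-conjugate of $\eta$. Correcting it by an element of $\dL$, we get an element of $\Gamma$ outside $\dG_2\times Z_\eta$ which inverts $A$. It acts by $-1$ on the centers of $\Lie Z_\eta$ and $\dhh$. Hence $\C[B]_2$ has no $\Gamma$-invariants, and (\ref{hyp}) holds.
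\end{proof}

Apply proposition \ref{structure}. There is only one closed $\dG_2$-orbit over the vertex of $B$, so $\Gamma o=\dG_2o$. Define
$$D=\Gamma_o\cap(\dG_2\times Z_\eta),\qquad S=\Gamma_o\cap\dG_2 .$$
Then $D$ maps onto $Z_\eta$ with kernel $S$. Since $p_1(o)=e$, the moment map of $Z_\eta$ vanishes at $o$. So $\eta'$ takes values in $\dG_2$, and $D\subset Z_{\eta'}\times Z_\eta$. We obtain
\begin{equation}\label{induced}
M_\eta=\dG_2\times^S\Sigma,\qquad\C[\Sigma]\cong\C[Y]\otimes\Sym(\dg_2^{\,e'}/\Lie S).
\end{equation}
The definition of $M$ used only the root data and $\Lambda\subset\Lambda_G$, so $\eta'$, $D$ and $Y$ depend only on these and on $\eta$.

\begin{lemma}
The group $S$ is connected.
\end{lemma}
\begin{proof}
Let $M'=\dG_2\times^{S^0}\Sigma$, an \'etale Galois cover of $M_\eta$ with group $S/S^0$. The variety $B'=M'\git\dG_2=\Sigma\git S^0$ is normal and irreducible, and $B$ is its quotient by $S/S^0$.

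By (\ref{fibre}), closed $\dG_2$-orbits over a general point of $\fc$ have connected stabilizers. These are trivial for restriction, and conjugate to the kernel of $\dL\to\dT_H$ for induction. The cover $M'$ is trivial over such an orbit. So $S/S^0$ acts freely on the part of $B'$ over a dense open subset of $\fc$.

Let $B^\circ\subset B$ be the set of points whose image in $\cS$ is regular. The map $M^\circ\cap M_\eta\to B^\circ$ is smooth and surjective. So $B'\to B$ has a local analytic section near each point of $B^\circ$. As $B'$ is normal and the cover is Galois, it is \'etale over $B^\circ$.

The map $B\to\fc$ is flat, and the complement of $B^\circ$ has codimension at least $2$ in each fibre. Thus $B'\to B$ is \'etale of degree $|S/S^0|$ outside a set of codimension at least $3$. The variety $B$ is a complete intersection, so Grothendieck's purity theorem \cite[X.3.4]{SGA2} shows that the cover is \'etale everywhere. Its fibre over the vertex is one point. Hence $S=S^0$.
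\end{proof}

\subsection{The moments as traces}
For an irreducible representation $V$ of $\dG_2$, let $E_V=\Mor_{\dG_2}(M_\eta,V^*)$ be the space of equivariant morphisms. It is a finitely generated graded $\C[B]$-module with an action of $Z_\eta$. For any such module $E$ we put
$$\tau(E)=\sum_n\tr(s\mid E_n)\,q^{-n/2}.$$
The series converges absolutely, since $s$ lies in a compact group.

\begin{lemma}\label{trace}
We have $\tau(\C[B])\ne0$ and $\displaystyle\int_{H(F)}f_V(h)\varphi_t(h)\,dh=\tau(E_V)/\tau(\C[B])$.
\end{lemma}
\begin{proof}
Replacing $R$ by $\tilde R$ multiplies $\tau(E_V)$ by a positive constant independent of $V$, so we work with $\tilde R$. Restriction to $\cS$ is exact on $\dG_1$-equivariant $\C[\dg_1^*]$-modules, because $\dG_1\times\cS\to\dg_1^*$ is smooth. The pair $(s,q^{-1/2})$ acts on $M_\eta$ as the element $t=s\,\eta(q^{1/2})$ of $\dG_1$ together with the old action of $q^{-1/2}$. So lemma \ref{N}(2) and (\ref{macd}) give
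\begin{equation}\label{ratio}
\tau(N^{G_1}_\mu|_\cS)=k_\mu(t,q^{-1/2})\,\tau(\C[\cS])=\varphi_t(\varpi^\mu)\,\tau(N^{G_1}_0|_\cS).
\end{equation}
The number $\tau(\C[\cS])$ is the inverse of a determinant, so $\tau(N_0^{G_1}|_\cS)\neq0$.

\textbf{Restriction:} By lemma \ref{leading}, the module $\Mor_{\dH}(\Spec\tilde R,V^*)$ has a finite filtration by graded $\dG$-equivariant $\C[\dg^*]$-submodules with quotients
$$\epsilon_\mu^{-1}\,(V^*)^{-\mu}\otimes_{\C[\ft]}\bar N_\mu\qquad(\mu\in\Lambda).$$
The factor $\epsilon_\mu^{-1}$ has degree $-2d_\mu$. The free module $(V^*)^{-\mu}$ has graded rank $f_{V^*}(\varpi^{-\mu})=f_V(\varpi^\mu)$. Passing from $N_\mu^G$ to $\bar N_\mu$ multiplies (\ref{ratio}) by $(1-q^{-1})^{\dim\ft_G-\dim\ft}$. Hence, with a constant $C\ne0$ independent of $V$,
$$\tau(E_V)=C\sum_{\mu\in\Lambda}q^{d_\mu}f_V(\varpi^\mu)\varphi_t(\varpi^\mu)=C\int_{H(F)}f_V\varphi_t ,$$
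where the last step is (\ref{cells}) and the Cartan decomposition.

\textbf{Induction:} Now the quotients are $\epsilon_\mu^{-1}N^H_{-\mu}\otimes_{\C[\ft_G]}(V^*)^\mu$. In the same way
$$\tau(E_V)=C\sum_{\mu\in\Lambda}q^{d_\mu}f_V(\varpi^{-\mu})\varphi_t(\varpi^{-\mu})=C\int_{H(F)}f_V\varphi_t$$
with $C\neq0$, since Haar measure is invariant under inversion.

In both cases the trivial representation $V$ shows that $C=\tau(\C[B])$.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
By (\ref{induced}), restriction to $\Sigma$ identifies $E_V$ with $\Mor_S(\Sigma,V^*)$. Let $k\in D_s$. For $f\in E_V$, $x\in\Sigma$ and $z\in\Gm$, equivariance gives
$$f(sz\cdot x)=k^{-1}\eta'(z)\,f\big((k,s)\,z*x\big).$$
The right side defines an operator on all of $\C[\Sigma]\otimes V^*$. The set $D_s$ is a coset of a maximal compact subgroup of $S$. So the average of these operators over $k\in D_s$ is the projection onto $\Mor_S(\Sigma,V^*)$ followed by pullback by $(s,z)$. Take $z=q^{-1/2}$. The ring $\C[\Sigma]$ is positively graded, so the traces converge uniformly in $k$. By (\ref{induced}) the trace on $\C[\Sigma]$ is $L(k,s)$. Therefore
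$$\tau(E_V)=\int_{D_s}L(k,s)\,\chi_{V^*}\big(k^{-1}\eta'(q^{-1/2})\big)\,dk=\int_{D_s}L(k,s)\,\chi_V\big(k\,\eta'(q^{1/2})\big)\,dk .$$
In particular $c=\tau(\C[B])$, and lemma \ref{trace} gives the proposition. This completes the proofs of theorem \ref{main} and corollary \ref{decay}.
\end{proof}

\end{document}
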